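# The minimal Hausdorff dimension of hedgehogs with a given rotation number

Claude

*Autonomous unpublished manuscript*

**Abstract.** *For every non-Brjuno number $\alpha$ we determine the least Hausdorff dimension of a hedgehog of a non-linearisable holomorphic map with rotation number $\alpha$. It equals $1+1/\tau(\alpha)$, where $\tau(\alpha)\in[1,\infty]$ is computed from the continued fraction of $\alpha$. Thus hedgehogs of dimension 1 exist exactly when $\tau(\alpha)=\infty$, and there are rotation numbers for which every hedgehog has dimension 2.*

*AMS Subject Classification: 37F50*

## 1. Introduction.

Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be a holomorphic germ with irrational rotation number $\alpha$. It is called *linearisable* if it is holomorphically conjugate to its linear part near $0$. Whether this is forced by $\alpha$ was settled by Siegel, Brjuno and Yoccoz. Write $\|x\|$ for the distance from $x$ to $\mathbf Z$, and put
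$$\alpha_0=\|\alpha\|,\quad \alpha_{n+1}=\|1/\alpha_n\|,\quad \ell_n=\log(1/\alpha_n),\quad Q_n=(\alpha_0\cdots\alpha_{n-1})^{-1}.$$
The numbers $Q_n$ are comparable to the denominators of the nearest-integer continued fraction of $\alpha$. All germs with rotation number $\alpha$ are linearisable if and only if $\alpha$ is a *Brjuno number*, that is, $\sum\ell_n/Q_n<\infty$ (see [Y1]).

Non-linearisable germs still have non-trivial invariant continua.

**Theorem (Perez-Marco, [PM1]).** *Suppose that $f$ and $f^{-1}$ are univalent near the closure of a Jordan domain $\Omega\ni0$. Then $\overline\Omega$ contains a full continuum $K$ which contains $0$, meets $\partial\Omega$, and satisfies $f(K)=f^{-1}(K)=K$.*

For non-linearisable $f$ these continua are called *hedgehogs*. Using Perez-Marco's tube-log Riemann surfaces ([PM2]), Biswas constructed in [B1] a Cantor set of commuting maps with a common hedgehog of Hausdorff dimension 1. In [B2], using a refinement due to Chéritat ([Ch]), he obtained hedgehogs of positive area. In both cases the rotation numbers are produced by the construction and are extremely Liouville. For quadratic polynomials, Cheraghi, DeZotti and Yang ([CDY]) proved that the post-critical set has dimension 2 when $\alpha$ is non-Herman and of high type, and Lim ([L]) proved that it has zero area for every $\alpha$.

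These results leave open which rotation numbers admit a hedgehog of dimension 1, and how thin a hedgehog can be for the others. We answer both questions. The answer uses the functions with which Yoccoz defined the Herman condition ([Y2]; see [CDY] for the nearest-integer version). For $0<\theta<1/2$ and $\ell=\log(1/\theta)$, let
$$h_\theta(x)=e^x\quad(x\le\ell),\qquad h_\theta(x)=(x-\ell+1)/\theta\quad(x\ge\ell).$$
Put $h_n=h_{\alpha_n}$ and $R_n=h_{n-1}\circ\dots\circ h_0$, and define
$$\tau(\alpha)=\inf_{y\ge2}\ \limsup_{n\to\infty}\ \frac{\log\ell_n}{\log R_n(y)} .$$
We shall see that $1\le\tau(\alpha)\le\infty$ when $\alpha$ is not Brjuno.

**Main Theorem.** *Let $\alpha$ be any irrational number which is not Brjuno.*

**(A)** *There is a non-linearisable map $f(z)=e^{2\pi i\alpha}z+O(z^2)$, with $f$ and $f^{-1}$ univalent near the closed unit disk $\overline{\mathbf D}$, all of whose hedgehogs in $\overline{\mathbf D}$ have Hausdorff dimension exactly $1+1/\tau(\alpha)$.*

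**(B)** *Every hedgehog of every germ with rotation number $\alpha$ has Hausdorff dimension at least $1+1/\tau(\alpha)$.*

*In particular, a hedgehog of dimension 1 with rotation number $\alpha$ exists if and only if $\tau(\alpha)=\infty$.*

Examples are given in section 4. One has $\tau(\alpha)=\infty$ whenever $\log\ell_n/\log Q_n$ is unbounded, and also for some numbers which barely fail the Brjuno condition. Every value in $[1,\infty)$ is taken by $\tau$ at some non-Brjuno number.

## 2. The construction.

### 2.1 General idea of the construction.

Following Yoccoz ([Y1]) and Perez-Marco ([PM2]), we build the map from its successive renormalisations. At each level we cut the time-one map of an explicit vector field along a line, and sew it back using the map of the next level. At most levels the field is of the simplest kind, so that heights grow no faster than $h_n$ prescribes. At a sparse sequence of levels it has a zero of high multiplicity $m$, which confines the hedgehog to strips of width about $1/m$. The idea of making the hedgehog thin at a deep level and transporting a covering to level 0 is that of [B1].

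**2.1.1) Notation and arithmetic.**

Let $\mathbf H_s=\{\operatorname{Im}z>s\}$, $\mathbf H=\mathbf H_0$, $T(z)=z+1$ and $E(z)=e^{2\pi iz}$. A small universal constant $\delta>0$ will be fixed in 2.1.5. The letter $A$ denotes universal constants independent of $\delta$, while $C,c>0$ denote constants depending only on $\delta$.

Let $S(\theta)$ be the compact class of holomorphic maps $F:\mathbf H\to\mathbf C$ commuting with $T$, such that $|F'-1|\le\delta$ and $F(z)-z\to\theta$ as $\operatorname{Im}z\to+\infty$. These maps are univalent, and the Schwarz lemma gives
$$|F(z)-z-\theta|\le\delta e^{-2\pi\operatorname{Im}z}.$$
From now on $0<\theta<1/2$, $\ell=\log(1/\theta)$ and $h=h_\theta$. Since $h'(x)=\min(e^x,1/\theta)$, the function $h$ is increasing and convex, and
$$h(x)\ge2x,\qquad h(x+b)\ge h(x)+2b\qquad(x\ge1,\ b\ge0).\tag{1}$$

**Lemma 2.1.** *Let $\alpha$ be non-Brjuno and $b\ge0$. No infinite sequence $(Y_n)_{n\ge n_0}$ satisfies $Y_n\ge\ell_n+b$ and $Y_{n+1}=h_n(Y_n-b)$ for all $n$. In particular $R_n(y)<\ell_n$ infinitely often for each $y$, and $\tau(\alpha)\ge1$.*

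**Proof.** Such a sequence would satisfy $0<Y_{n+1}/Q_{n+1}\le Y_n/Q_n-(\ell_n-1)/Q_n$. As $Q_n\ge2^n$, summing gives $\sum\ell_n/Q_n<\infty$. $\diamondsuit$

**2.1.2) Renormalisation and invariant sets.**

A *renormalisation* of $F\in S(\theta)$ is a pair $(\chi,G)$, where $G\in S(1/\theta)$ and $\chi:\Sigma\to\mathbf H$ is univalent on a half-strip
$$\Sigma=\{-3<\operatorname{Re}w<1/\theta+3,\ \operatorname{Im}w>s\},\qquad s\ge0.$$
We require that $\chi(w)-\theta w$ have a finite limit as $\operatorname{Im}w\to+\infty$, and that
$$\chi(w+1)=F(\chi(w)),\qquad\chi(G(w))=\chi(w)+1\tag{2}$$
whenever the arguments of $\chi$ lie in its domain. Let $\Sigma_0$ be the part of $\Sigma$ where $-1\le\operatorname{Re}w\le1/\theta+1$.

We identify $S(1/\alpha_n)$ with $S(\alpha_{n+1})$, and $S(\alpha)$ with $S(\alpha_0)$, by subtracting an integer and, if necessary, conjugating by $w\mapsto-\bar w$. Changes of variable between levels may therefore be antiholomorphic. We call them *conformal* in either case.

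A set $K\subset\mathbf H_s$ is *$F$-invariant in $\mathbf H_s$* if it is closed in $\mathbf H_s$, $K+1=K$, and $z\in K\Leftrightarrow F(z)\in K$ whenever $z,F(z)\in\mathbf H_s$. A *piece* of $K$ is a subset $P$, open in $K$ and closed in $\mathbf C$, with $P+1=P=F(P)$. A piece is *low* if $\operatorname{Im}z$ is bounded on it. It is a *cap* if it contains $K\cap\mathbf H_b$ for some $b$. Pieces will allow us to carry the connectedness of a hedgehog from one level to the next.

**Lemma 2.2.** *Let $(\chi,G)$ be a renormalisation of $F$, let $K$ be $F$-invariant in $\mathbf H$, and put $K'=\chi^{-1}(K)+\mathbf Z$. Then $K'$ is $G$-invariant in $\mathbf H_s$, and $K'\cap\Sigma=\chi^{-1}(K)$. If $P'$ is a piece of $K'$, then $P=\chi(P'\cap\Sigma_0)+\mathbf Z$ is a piece of $K$. If $P'$ is non-empty, low, or a cap, then so is $P$.*

**Proof.** The first equation of (2) gives $K'\cap\Sigma=\chi^{-1}(K)$. The second, applied for $0\le\operatorname{Re}w<1$, gives the invariance of $K'$.

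Any point of $P'\cap\Sigma$ can be brought into $\Sigma_0$ by iterating $G^{\pm1}$ within $\Sigma$. Hence $P=\chi(P'\cap\Sigma)+\mathbf Z$, and $P$ is open in $K$. It is closed in $\mathbf C$ because $P'\cap\Sigma_0$ is closed and $\operatorname{Im}\chi\to+\infty$ at infinity. The equality $F(P)=P$ follows from (2) and $P'+1=P'$.

By Rouché's theorem, every sufficiently high point is an integer translate of $\chi(w)$ for some high $w\in\Sigma_0$. So caps give caps. The other two assertions are clear. $\diamondsuit$

**2.1.3) Sewing.**

We need a quantitative form of the usual quasiconformal construction of Fatou coordinates.

**Lemma 2.3.** *Let $0<\lambda\le1$, and let $\epsilon>0$ be less than a small universal constant. Let $g$ be holomorphic near $i[1,\infty)$, with $|g(it)|,|g'(it)|\le\epsilon\lambda e^{-\lambda t}$. On*
$$\Pi=\{x+it+xg(it):0\le x\le1,\ t\ge1\}$$
*there is a continuous function $\phi$, holomorphic in the interior, such that $\phi(z+1+g(z))=\phi(z)+1$ on $i[1,\infty)$ and $|\phi(z)-z|\le A\epsilon e^{-\lambda\operatorname{Im}z}$ on $\Pi$.*

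**Proof.** The map $p(x+it)=x+it+xg(it)$ is a diffeomorphism of the half-strip onto $\Pi$. Its Beltrami coefficient satisfies $|\mu|\le A\epsilon\lambda e^{-\lambda t}$. Regard $\mu$ as a function on $\mathbf C/\mathbf Z$ which vanishes for $t<1$.

The kernel $k(z)=\cot\pi z+i$ is a fundamental solution of $\bar\partial$ on this cylinder. The periodic Beurling transform $\mathcal Bv=\partial(k*v)$ is bounded on $L^4$ by the Calderón–Zygmund theorem. A Neumann series therefore solves $v=\mu(1+\mathcal Bv)$ with $\|v\|_4\le A\epsilon$. By this equation, the $L^4$ norm of $v$ on the band $j\le t\le j+1$ is at most $A\epsilon\lambda e^{-\lambda j}$.

The kernel $k$ is locally in $L^{4/3}$, bounded at the lower end of the cylinder, and $O(e^{-2\pi\operatorname{Im}z})$ at the upper end. So $u=k*v$ is continuous, and
$$|u(z)|\le A\epsilon\lambda\sum_{j\ge1}e^{-\lambda j}\min\big(1,e^{-2\pi(\operatorname{Im}z-j)}\big)\le A\epsilon e^{-\lambda\operatorname{Im}z}.$$
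Since $\mathrm{id}+u$ and $p$ solve the same Beltrami equation, $\phi=(\mathrm{id}+u)\circ p^{-1}$ is as required. $\diamondsuit$

When $g$ is defined and small on a larger region, we extend $\phi$ by the equation $\phi(z+1+g(z))=\phi(z)+1$. The extension is continuous across the seams, hence holomorphic.

**2.1.4) The model vector fields.**

Call $(\theta,m)$ *admissible* if either $m=0$ and $\theta>\delta$, or $m\ge1$ is an integer and $\theta\le\delta^m$. Put
$$V=\theta,\quad a=50\quad(m=0);\qquad V(z)=(\theta^{1/m}+\delta E(z))^m,\quad a=\frac1{8m}\quad(m\ge1).$$
For small $\delta$ we have, in all cases,
$$|V|\le\min(1/2,\ a/100,\ a^2/100)\quad\text{on }\mathbf H.\tag{3}$$

**Lemma 2.4.** *There are $s_0<0$ and a univalent map $\psi$ of $\mathbf H_{s_0}$ onto a domain $D$, with $\psi'=V\circ\psi$ and $\psi(w+1/\theta)=\psi(w)+1$. Writing $\Phi=\psi^{-1}$, we have:*

(a) *$\Phi(iy)=i\int_0^ydt/V(it)$ for $y\ge0$, and $\operatorname{Im}\psi(w)\ge\operatorname{Im}\psi(i\operatorname{Im}w)$. If $0\le\operatorname{Re}w\le1/\theta$, then $0\le\operatorname{Re}\psi(w)\le1$.*

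(b) *The half-strip $S=\{|\operatorname{Re}z|<a,\ \operatorname{Im}z>1/2\}$ lies in $D$, and $\operatorname{Im}\Phi(z)\ge\operatorname{Im}z$ on $S$.*

(c) *If $m\ge1$, $z\in D$ and $\delta|E(z)|\ge2\theta^{1/m}$, then $\operatorname{dist}(\operatorname{Re}z,\frac12\mathbf Z)\le1/m$.*

(d) *If $m=1$, then $|V|\ge\max(\theta/2,\delta|E|)$ on $D$.*

**Proof.** For $m=0$ take $\psi(w)=\theta w$. Let $m\ge1$ and $\eta=\delta\theta^{-1/m}E(z)$, so that $V=\theta(1+\eta)^m$. Let $W$ be the set of $z$ with $|\arg(1+\eta)|<\gamma$, where $\gamma=\pi/2m$. This sector of the $\eta$-plane is convex and contains $0$. Hence $W$ meets each vertical line in an upper half-line or in the whole line. On $W$ we have $\operatorname{Re}V>0$.

Define $\Phi(z)=\int_0^zdz/V$ on $W$. Then $\Phi(z+1)=\Phi(z)+1/\theta$, and for some constant $s_0$,
$$2\pi\theta\,(\operatorname{Im}\Phi(z)-s_0)=\operatorname{Re}\int_\eta^\infty\frac{d\xi}{\xi(1+\xi)^m}.\tag{4}$$
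The residues are real, so the right side does not depend on the path. Taking $z=0$ shows that $s_0<0$.

On the boundary rays $\xi=-1+\rho e^{\pm i\gamma}$, the real part of the integrand is
$$-\frac{\sin\gamma\ d\rho}{\rho^m|\rho-e^{i\gamma}|^2},$$
so the right side of (4) is negative on these rays. It tends to $0$ as $\eta\to\infty$, and to $-\infty$ as $\eta\to-1$ along $(-1,0)$. Therefore, along each vertical line in $W$, $\operatorname{Im}\Phi$ increases strictly from a limit at most $s_0$ to $+\infty$.

For $s>s_0$ the level set $\{\operatorname{Im}\Phi=s\}$ is thus a 1-periodic graph over $\mathbf R$, which $\Phi$ maps increasingly onto $\mathbf R+is$. So $\Phi$ maps $D=\{z\in W:\operatorname{Im}\Phi>s_0\}$ conformally onto $\mathbf H_{s_0}$. The graphs are tangent to $V$, so their slopes have the sign of $\sin(2\pi\operatorname{Re}z)$, and their lowest points lie over the integers. This proves (a).

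For $|\operatorname{Re}z|<a$ we have $|\arg(1+\eta)|\le|\arg\eta|<\pi/4m$, so $z\in W$ and $|\arg V|<\pi/4$. For $x+iy\in S$, the function $\operatorname{Im}\Phi$ therefore increases along the segment from $i(y-|x|)$ to $x+iy$. By (3), $\operatorname{Im}\Phi(x+iy)\ge2(y-|x|)\ge y$, which is (b).

If $z\in W$ and $|\eta|\ge2$, then $|\operatorname{Im}\eta|\le\gamma|1+\eta|\le3|\eta|/m$. So $|\sin(2\pi\operatorname{Re}z)|\le3/m$, which gives (c). For $m=1$, (4) shows that $|1+\eta|>|\eta|$ on $D$, which gives (d). $\diamondsuit$

**2.1.5) Inverse renormalisation.**

**Proposition 2.5.** *There is a universal $C_0$ with the following property. Given an admissible pair $(\theta,m)$ and $G\in S(1/\theta)$, there is $F\in S(\theta)$ with a renormalisation $(\chi,G)$, whose half-strip $\Sigma$ depends only on $(\theta,m)$. For $w\in\Sigma$, $z=\chi(w)$ and $x=2\pi\operatorname{Im}z+C_0$:*

(i) *$|\chi'(w)|\le1$. If $|\operatorname{Re}w|\le1/2$, then $\operatorname{Im}w\ge s+2\operatorname{Im}z-3$.*

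(ii) *$\operatorname{Im}w$ and $1/|\chi'(w)|$ are bounded in terms of $\theta$, $m$ and an upper bound for $\operatorname{Im}z$.*

(iii) *If $m\le1$ and $\operatorname{Im}z\ge4$, then $2\pi\operatorname{Im}w\le h(x)$ and $1/|\chi'(w)|\le h'(x)^{1+C/\operatorname{Im}z}$.*

(iv) *If $m\ge1$ and $x\le\ell/m$, then $(\chi(\Sigma)+\mathbf Z)\cap B(z,1)$ can be covered by $Cm$ disks of radius $1/m$.*

**Proof.** On $S$ put $\hat G=\psi\circ G\circ\Phi=\mathrm{id}+1+g$. Then $g(z)=\psi(G(w)-1/\theta)-\psi(w)$, where $w=\Phi(z)$. By (3) and Lemma 2.4 (a), (b), we have $|g|\le\delta a^2e^{-2\pi\operatorname{Im}z}$.

By Cauchy's estimate, Lemma 2.3 applies with $\lambda=1$ and $\epsilon=A\delta a$. Using $\phi\circ\hat G=\phi+1$ a bounded number of times, extend $\phi$ to $\{-a/2<\operatorname{Re}z<1+a/2,\ \operatorname{Im}z>2\}$. There $|\phi(z)-z|\le A\delta ae^{-\operatorname{Im}z}$. Using Cauchy's estimate again, we fix $\delta$ so small that
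$$|\phi(z)-z|\le\tfrac1{100}\min(1,a)\,e^{-\operatorname{Im}z},\qquad|\phi'(z)-1|\le\tfrac1{100}e^{-\operatorname{Im}z}\tag{5}$$
on $\Omega=\{-a/4<\operatorname{Re}z<1+a/4,\ \operatorname{Im}z>3\}$. In particular $\phi$ is univalent on $\Omega$.

Let $M$ be the time-one map of $V$ on $\mathbf H_1$. It moves points by at most $\min(1/2,a/100)$. Since $M\circ\psi=\psi\circ T$, it commutes with $\hat G$. Hence $\tilde F=\phi\circ M\circ\phi^{-1}$ is defined on $\{-a/8<\operatorname{Re}z<1+a/8,\ \operatorname{Im}z>4\}$ and commutes there with $T$.

The function $\tilde F-\mathrm{id}$ thus extends periodically to $\mathbf H_4$. It is bounded by 1 and tends to $\theta$. By the Schwarz lemma, $|\tilde F'-1|\le\delta$ on $\mathbf H_{b_0}$ for a universal $b_0\ge4$. Set
$$F(z)=\tilde F(z+ib_0)-ib_0,\qquad\chi=\phi\circ\psi-ib_0,\qquad s=\operatorname{Im}\Phi(i(b_0+1)).$$
By (3) and (a), $\psi(\Sigma)\subset\Omega\cap\mathbf H_{b_0+1}$. If $w$ and $G(w)$ lie in $\Sigma$, then $|\operatorname{Re}w|<4$, so $\psi(w)\in S$. It follows that $(\chi,G)$ is a renormalisation of $F\in S(\theta)$.

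The remaining properties use only (5). Put $C_0=2\pi(b_0+2)+\log(2/\delta)$ and $\zeta=\psi(w)$, so that $|\zeta-ib_0-z|\le1/100$.

Since $|\psi'|\le1/2$ on $\mathbf H$, we have $|\chi'|\le1$. For $|\operatorname{Re}w|\le1/2$ the same bound gives $\operatorname{Im}z\le3/2+(\operatorname{Im}w-s)/2$. This is (i). By (a),
$$\operatorname{Im}w\le\int_0^{\operatorname{Im}\zeta}\frac{dt}{V(it)}.$$
So a bound on $\operatorname{Im}z$ confines $w$ to a compact subset of $\mathbf H_{s_0}$, which gives (ii).

Let $m\le1$. Then $1/V(it)\le h'(2\pi t+\log(1/\delta))$, and integrating gives $2\pi\operatorname{Im}w\le h(x)$. For the derivative there are two cases.

- If $\theta<e^{-\operatorname{Im}z}$, then $h'(x)\ge e^{\operatorname{Im}z}$. Also $1/|\chi'(w)|\le3h'(x)$, by (d) if $m=1$ and directly if $m=0$.
- If $\theta\ge e^{-\operatorname{Im}z}$, then $h'(x)=1/\theta>2$ and $|V(\zeta)|\ge\theta(1-e^{-\operatorname{Im}z})$. So $1/|\chi'(w)|\le(1+3e^{-\operatorname{Im}z})h'(x)$.

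In both cases (iii) follows.

Finally, suppose that $x\le\ell/m$ and that an integer translate of $\chi(w')$ lies in $B(z,1)$. By the choice of $C_0$, (c) applies to $\psi(w')$. So $\psi(w')$ lies within $1/m$ of one of three fixed vertical segments of length 4. The map $\phi$ is 2-Lipschitz, and only boundedly many translations occur. This proves (iv). $\diamondsuit$

**2.1.6) The limit dynamics.**

Let $(m_n)_{n\ge0}$ be given, with every pair $(\alpha_n,m_n)$ admissible. Starting at level $N$ with the translation by $\alpha_N$, apply Proposition 2.5 down to level 0. Let $N\to\infty$ along a diagonal subsequence. The classes $S(\alpha_n)$ are compact, and (2) and (5) pass to the limit. We obtain maps $F_n\in S(\alpha_n)$ with renormalisations $(\chi_n,F_{n+1})$ satisfying (i)–(iv) for all $n$.

Define $f$ by $f(E(z-5i))=E(F_0(z)-5i)$, regarding $F_0$ as an element of $S(\alpha)$. Then $f$ has rotation number $\alpha$, and $f^{\pm1}$ are univalent near $\overline{\mathbf D}$.

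Let $K\subset\overline{\mathbf D}$ be any continuum with $0\in K=f(K)$. Put $K_0=E^{-1}(K)+5i$ and $K_{n+1}=\chi_n^{-1}(K_n)+\mathbf Z$.

**Lemma 2.6.** *For all $n$ we have $K_n\subset\mathbf H_{4+n}$. Every point of $K_n$ is an integer translate of $\chi_n(w)$, for some $w\in K_{n+1}$ such that $\chi_n$ is defined on $B(w,1)$.*

**Proof.** We show by induction that $K_n\subset\mathbf H_{4+n}$ is closed in $\mathbf C$, satisfies $F_n(K_n)=K_n$, and has no non-empty low piece. For $n=0$ this holds because $K$ is connected and contains $0$.

Assume it for $n$. By periodicity and (i), $K_{n+1}\subset\mathbf H_{s+5+n}$. So $K_{n+1}$ is closed in $\mathbf C$, and $F_{n+1}(K_{n+1})=K_{n+1}$. By Lemma 2.2 it has no non-empty low piece. This completes the induction.

Moreover $K_{n+1}$ is a cap of itself, so $\chi_n(K_{n+1}\cap\Sigma_0)+\mathbf Z$ is a cap of $K_n$. Its complement in $K_n$ is a low piece, hence empty. $\diamondsuit$

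Thus each $z_0\in K_0$ begins a *chain* of points $z_j\in K_j$, with $z_j\in\chi_j(z_{j+1})+\mathbf Z$ and $\operatorname{Im}z_j>4+j$. As $|\chi_j'|\le1$, composing the corresponding translates of $\chi_0,\dots,\chi_{n-1}$ gives a conformal map $\Theta$ on $B(z_n,1)$ with
$$\Theta(z_n)=z_0,\qquad\Theta^{-1}(K_0)\subset K_n.\tag{6}$$

### 2.2 Hedgehogs of Hausdorff dimension at most $1+1/\tau$.

**Proposition 2.7.** *If $\tau=\tau(\alpha)>1$, the integers $m_n$ can be chosen so that every continuum $K$ as in 2.1.6 has Hausdorff dimension at most $1+1/\tau$.*

**Proof.** Fix $1<t_1<t_2<\cdots$ tending to $\tau$. We choose inductively a sequence of *thin* levels $n_1<n_2<\cdots$. At every other level we take $m_n=1$ if $\alpha_n\le\delta$, and $m_n=0$ otherwise.

Suppose $m_j$ has been chosen for $j<p$, where $p=n_{k-1}+1$ (and $p=0$ if $k=1$). Consider chains with $\operatorname{Im}z_0\le k$. By (ii) there is a number $L$, independent of all later choices, such that
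$$2\pi\operatorname{Im}z_p\le L,\qquad\prod_{j<p}|\chi_j'(z_{j+1})|^{-1}\le L.$$
Put $y=L+2C_0$, and suppose that none of the levels $p,\dots,n-1$ is thin. By (iii) and (1), induction on $j$ gives
$$2\pi\operatorname{Im}z_j+2C_0\le R_j(y)\qquad(p\le j\le n).\tag{7}$$
Write $R=R_n(y+1)$. By convexity, $\prod_{j<n}h_j'(R_j(y))=R_n'(y)\le R$. So (iii) also gives
$$|\Theta'(z_n)|^{-1}\le L\prod_{p\le j<n}h_j'(R_j(y))^{1+C/(4+j)}\le R^{1+o(1)}\qquad(n\to\infty).$$
Since $t_k<\tau$, we have $\ell_n\ge R_n(y+1)^{t_k}$ for infinitely many $n$. Choose such an $n=n_k\ge p$, so large that $R\ge\max(2^k,1/\delta)$ and $|\Theta'(z_n)|\ge R^{-1-1/k}$ for all these chains. Put
$$m_n=m=\lfloor\ell_n/R\rfloor\ge\tfrac12R^{t_k-1}.$$
Then $\ell_n/m\ge R$, so $(\alpha_n,m)$ is admissible. This completes the choice of parameters.

We now cover $X_k=K_0\cap\{0\le\operatorname{Re}z\le1,\ \operatorname{Im}z\le k\}$. For each $z_0\in X_k$ choose a chain and put $d=|\Theta'(z_n)|$, where $n=n_k$. Thus $R^{-1-1/k}\le d\le1$. By Koebe's theorems, $\Theta$ is $12d$-Lipschitz on $B(z_n,1/2)$, and the image of this disk contains $B(z_0,d/8)$. By (7), property (iv) applies at $z_n$. Together with (6) and Lemma 2.6, it shows that $K_0\cap B(z_0,d/8)$ is covered by $Cm$ sets of diameter at most $Cd/m$.

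By Vitali's covering lemma, $X_k$ is covered by a family of these disks, of radii $d_i/8$, whose concentric disks of radii $d_i/40$ are disjoint. Comparing areas gives $\sum d_i^2\le Ck$.

Fix $\sigma$ with $1+1/\tau<\sigma<2$. The resulting covering of $X_k$ satisfies
$$\sum(\operatorname{diam})^\sigma\le Cm^{1-\sigma}\sum_id_i^\sigma\le Ck\,R^{(1+1/k)(2-\sigma)-(t_k-1)(\sigma-1)}.$$
The exponent tends to $1-\tau(\sigma-1)$, which is negative or $-\infty$. Since $R\ge2^k$, these sums tend to $0$. The sets $X_k$ increase, so each has zero $\sigma$-dimensional Hausdorff measure. The same follows for $K_0$ and for $K$. $\diamondsuit$

## 3. The lower bound.

### 3.1 General idea of the proof.

We now renormalise an arbitrary map, following a disk of radius $Y/2$ at height at least $Y$. As long as $Y$ exceeds $\ell_n$ by a constant, the change of variable is almost affine on this disk. Once this fails, the map is extremely close to a flow. A length estimate then shows that the region filled by the closed orbits of the flow has width at least $cY/\ell_n$ at a definite proportion of heights. So the strips of section 2 are as thin as possible. Repeating these steps produces a measure on the hedgehog.

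In this section all renormalisations have $s=0$, and $\chi$ is univalent and satisfies (2) on the larger domain
$$U=\{w\in\mathbf H:|\operatorname{Re}w|<\operatorname{Im}w+4/\theta\},$$
with $\chi(U)\subset\mathbf H$. In the notation of Lemma 2.2, (2) then gives $\chi(K'\cap U)\subset K$.

**3.1.1) Maps close to translations.**

The first lemma is a version of Yoccoz's renormalisation ([Y1]).

**Lemma 3.1.** *There is a universal $\epsilon_1>0$ with the following property. Let $F$ be holomorphic on $\mathbf H$ and commute with $T$. Assume that $F(z)-z\to\theta$ at $+i\infty$ and $|F(z)-z-\theta|\le\epsilon\theta^2$, where $\epsilon\le\epsilon_1$. Then there are $G\in S(1/\theta)$ and a univalent $\chi:U\to\mathbf H$ satisfying (2) and*
$$|\chi(w)-\theta(w+5i)|+|\chi'(w)-\theta|\le C\epsilon\theta e^{-\theta\operatorname{Im}w}.$$

**Proof.** Write $\hat F(v)=F(\theta v)/\theta=v+1+g(v)$. By the Schwarz lemma and Cauchy's estimate, $|g|,|g'|\le C\epsilon\theta e^{-2\pi\theta\operatorname{Im}v}$ for $\operatorname{Im}v\ge1$. Apply Lemma 2.3 with $\lambda=\theta$.

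A point $v$ of $\Gamma=\{\operatorname{Im}v>2,\ |\operatorname{Re}v|<\operatorname{Im}v+10/\theta\}$ reaches $\Pi$ after at most $C(\operatorname{Im}v+1/\theta)$ iterations of $\hat F^{\pm1}$. Its total deviation from an orbit of $T^{\pm1}$ is at most
$$C\epsilon(1+\theta\operatorname{Im}v)e^{-2\pi\theta\operatorname{Im}v}.$$
So $\phi$ extends to $\Gamma$, with $\phi\circ\hat F=\phi+1$ and $|\phi(v)-v|\le C\epsilon e^{-\theta\operatorname{Im}v}$.

By Rouché's theorem, $\phi$ has an inverse on $\{\operatorname{Im}v>3,\ |\operatorname{Re}v|<\operatorname{Im}v+9/\theta\}$. The function $\phi^{-1}-\mathrm{id}$ and its derivative satisfy the same estimate there. Put
$$\chi(w)=\theta\phi^{-1}(w+5i),\qquad G(w)=\phi\big(\phi^{-1}(w+5i)+1/\theta\big)-5i.$$
These satisfy (2). Since $\hat F$ commutes with translation by $1/\theta$, the map $G$ commutes with $T$. It therefore extends to $\mathbf H_{-1}$, with $|G(w)-w-1/\theta|\le C\epsilon e^{-\theta\operatorname{Im}w}$. So $G\in S(1/\theta)$ if $\epsilon_1$ is small. $\diamondsuit$

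**Lemma 3.2.** *There is a universal $C_1\ge1$ with the following property. Let $F\in S(\theta)$, $Y\ge\ell+C_1$ and $Y'=h(Y-C_1)$. Then $F$ has a renormalisation such that every $z$ with $\operatorname{Im}z\ge Y$ can be written $z=\chi(w)+k$, with $k\in\mathbf Z$ and $\operatorname{Im}w\ge Y'$, where moreover*
$$B(w,Y'/2)\subset U,\qquad\chi(B(w,Y'/2))+k\subset B(z,Y/2),$$
*and $|\chi'/\theta-1|\le C/Y'$ on $B(w,Y'/2)$.*

**Proof.** Take $b=\ell+C$ with $e^{-2\pi b}\le\epsilon_1\theta^3$. Apply Lemma 3.1 to $F(z+ib)-ib$ with $\epsilon=\epsilon_1\theta$, and add $ib$ to $\chi$.

Choose $k$ with $|\operatorname{Re}z-k|\le1/2$. For large $C_1$, Rouché's theorem gives a solution $w$ within distance 1 of $(z-k-ib)/\theta-5i$. It satisfies $|\operatorname{Re}w|\le1/\theta$ and $\operatorname{Im}w\ge(Y-b-3)/\theta\ge Y'$. Hence $B(w,Y'/2)\subset U$, and on this disk
$$|\chi'/\theta-1|\le C\theta e^{-\theta Y'/2}\le C/Y'.$$
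The image of the disk under $\chi+k$ lies within $\theta Y'/2+C$ of $z$. This is less than $Y/2$ when $C_1$ is large. $\diamondsuit$

**3.1.2) Maps close to the identity.**

The next lemma is a form of a theorem of Neishtadt ([N]). The proof is the discrete averaging argument of Gelfreich and Vieiro ([GV]). We write $\exp V$ for the time-one map of $V$.

**Lemma 3.3.** *Let $X$ be holomorphic and 1-periodic on $\mathbf H$, with $|X|\le\epsilon$. Let $N\ge1$ be an integer with $10N\epsilon<1$. There is a 1-periodic holomorphic $V$ on $\mathbf H_1$, with $|V|\le2\epsilon$ and the same limit as $X$ at $+i\infty$, such that*
$$|\exp V-(\mathrm{id}+X)|\le(10N\epsilon)^{N+1}\quad\text{on }\mathbf H_2.$$

**Proof.** For complex $\kappa$ with $|\kappa|\le1/(10N\epsilon)$, put $\Delta g=g\circ(\mathrm{id}+\kappa X)-g$. For $b\ge0$, Cauchy's estimate gives $\sup_{\mathbf H_{b+1/N}}|\Delta g|\le\frac12\sup_{\mathbf H_b}|g|$. Hence
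$$V_\kappa=\sum_{j=1}^N\frac{(-1)^{j-1}}j\Delta^{j-1}(\kappa X)$$
is bounded by $2|\kappa|\epsilon\le1/5$ on $\mathbf H_1$. The terms with $j\ge2$ vanish at $+i\infty$.

On formal power series in $\kappa$, the operator $1+\Delta$ is an algebra automorphism congruent to the identity modulo $\kappa$. Its logarithm is therefore a derivation. This is a formal vector field with time-one map $\mathrm{id}+\kappa X$, and it agrees with $V_\kappa$ modulo $\kappa^{N+1}$.

So for $z\in\mathbf H_2$, the holomorphic function $\kappa\mapsto\exp V_\kappa(z)-z-\kappa X(z)$ vanishes to order $N+1$ at $0$. It is bounded by 1. The Schwarz lemma at $\kappa=1$ gives the result, with $V=V_1$. $\diamondsuit$

**3.1.3) The width estimate.**

**Lemma 3.4.** *There are universal constants $0<c_1\le1/200$ and $C_2\ge C_1$ with the following property. Let $t\ge1$, and let $Y$ be large in terms of $t$. Let $F\in S(\theta)$ with $Y-C_1<\ell\le Y^t$, and put $r=c_1Y/\ell$.*

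*Then $F$ has a renormalisation such that, for every interval $J\subset[Y,\infty)$ of length $Y/100$, there are at least $Y/(400r)$ points $w_i\in U$ satisfying:*

- *the heights $\operatorname{Im}\chi(w_i)$ lie in $J$ and are at least $r$ apart;*
- *with $Y_i=r/|\chi'(w_i)|$, one has $B(w_i,Y_i)\subset U$ and $Y_i\ge h(Y-C_2)$.*

**Proof.** On $\mathbf H_{Y/2}$ we have $|F-\mathrm{id}|\le\epsilon:=\theta+e^{-\pi Y}$, and $\epsilon\le e^{-Y/2}$. Let $N=\lceil\ell\rceil$, so that $10N\epsilon\le e^{-10}$ for large $Y$. Put $b=Y/2+2$. Lemma 3.3 gives a field $V$ on $\mathbf H_{b-1}$, with limit $\theta$ at $+i\infty$, such that
$$|V|\le2\epsilon,\qquad|F-\exp V|\le\theta^{10}\ \text{ on }\mathbf H_b.$$

*Linearising the flow.* In the coordinate $E(z)$, the field $V$ has a simple zero at $0$ with eigenvalue $2\pi i\theta$, so it is locally linearisable. Thus on a high half-plane there is a map $\psi$ commuting with $T$, such that $\theta\psi'=V\circ\psi$ and $\psi(u)-u$ converges at $+i\infty$.

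Take the largest half-plane to which $\psi$ extends with values in $\mathbf H_b$. It is proper by Liouville's theorem, and we normalise it to be $\mathbf H$. Then $\inf\operatorname{Im}\psi=b$, for otherwise the complex flow of the bounded field $V$ would extend $\psi$ further.

The map $\psi$ is univalent. Indeed, $\psi(u)=\psi(u')$ implies $\psi(u+iv)=\psi(u'+iv)$ for all $v\ge0$, by uniqueness for the differential equation, and $\psi$ is injective on a high half-plane. Koebe's distortion theorem in the coordinate $E$ now gives
$$|\psi'(u)|\ge\tanh(\pi\operatorname{Im}u).\tag{8}$$

*Renormalising.* Let $\operatorname{Im}u>\theta$. By (8) and the one-quarter theorem, $\psi(B(u+\theta,\theta^5))$ contains the disk of radius $c\theta^6$ about $\psi(u+\theta)=\exp V(\psi(u))$. So it contains $F(\psi(u))$. Hence $\tilde F=\psi^{-1}\circ F\circ\psi$ is defined on $\mathbf H_\theta$, and $|\tilde F(u)-u-\theta|\le\theta^5$.

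Apply Lemma 3.1 to $\tilde F(u+i\theta)-i\theta$, obtaining $(\tilde\chi,G)$, and put $\chi=\psi(\tilde\chi+i\theta)$. Then $(\chi,G)$ is a renormalisation of $F$, and
$$|\chi'|\le4\epsilon\ \text{ on }U,\qquad|\chi'(w)|\ge c\theta\ \text{ for }\operatorname{Im}w\ge1/\theta.\tag{9}$$

*Choosing the points.* Take $u_0\in\mathbf H$ with $|\operatorname{Re}u_0|\le1/2$ and $\operatorname{Im}\psi(u_0)<b+1$. Put $w_0=u_0/\theta+i$. Then $|\chi(w_0)-\psi(u_0)|\le C\epsilon$, so $\operatorname{Im}\chi(w_0)<Y$. The image of the half-line $I=w_0+i[0,\infty)$ therefore passes through every height in $J$.

Call $w\in I$ *good* if $|\chi'(w)|\min(\operatorname{Im}w,1/\theta)\ge r$. We have $r\le2c_1$. So for small $c_1$, (9) shows that all points of $I$ with $\operatorname{Im}w\ge1/\theta$ are good. The image of the other points has length at most
$$\int_1^{1/\theta}\frac r v\,dv=r\ell\le Y/200.$$
The heights in $J$ of images of good points thus form a set of measure at least $Y/200$. A maximal $r$-separated subset has at least $Y/(400r)$ elements. Let $w_i$ be corresponding good points.

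By goodness $Y_i\le\min(\operatorname{Im}w_i,1/\theta)$, so $B(w_i,Y_i)\subset U$. By (9),
$$Y_i\ge\frac r{4\epsilon}\ge\frac{c_1}8\,\frac Y\ell\,\min(e^\ell,e^{\pi Y})\ge\frac{c_1}8e^{Y-C_1}.$$
Here we used that $e^\ell/\ell$ increases with $\ell$, and that $\ell\le Y^t$. The right side is $h(Y-C_2)$ for $C_2=C_1+\log(8/c_1)$. $\diamondsuit$

### 3.2 A measure on the hedgehog.

Let $\alpha$ be non-Brjuno with $\tau(\alpha)<\infty$. Fix $t>\tau(\alpha)$ and put $\sigma=1+1/t$. For every sufficiently large $y$,
$$\ell_n\le R_n(y)^t\quad\text{for all }n\ge0.\tag{10}$$
We take $y$ as large as needed below. The constants $C$ do not depend on it.

A *node* is a tuple $(n,F,K,z,Y)$, where $F\in S(\alpha_n)$, the set $K$ is $F$-invariant in $\mathbf H$ and has no cap, and
$$\operatorname{Im}z\ge Y\ge R_n(y)+2C_2 .$$
The set $K$ meets $B(z,2)$. Otherwise, by periodicity, it would miss the horizontal band of height 2 centred at $z$, and $K\cap\mathbf H_{\operatorname{Im}z}$ would be a cap. We identify the disk $B(z,Y/2)$ of a node with $\mathbf D$ by a similarity.

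**Proposition 3.5.** *To each node one can assign a number $0<\rho\le1/y$, finitely many nodes called its children, weights on the children with sum 1, and conformal maps $g_i:\mathbf D\to\frac12\mathbf D$ from the disks of the children into the disk of the node, such that:*

(a) *$g_i$ carries the invariant set of the child into that of the node;*

(b) *$\rho/2\le|g_i'(0)|\le2\rho$ and $\operatorname{diam}g_i(\mathbf D)\le16\rho$;*

(c) *the children with $g_i(0)$ in a given disk of radius $u\ge\rho$ have total weight at most $Cu^\sigma$.*

**Proof.** Put $Z_n=Y$. As long as $Z_j\ge\ell_j+C_1$, renormalise by Lemma 3.2 and put $Z_{j+1}=h_j(Z_j-C_1)$. By Lemma 2.1 this stops at some level $n'\ge n$. By (1), $Z_j\ge R_j(y)+2C_2$ throughout. Write $Z=Z_{n'}$ and $\beta=\alpha_n\cdots\alpha_{n'-1}$, so that $\beta Z\le Y$.

By (10), Lemma 3.4 applies at level $n'$ with $Z$ in place of $Y$, and
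$$c_1Z^{1-t}\le r\le1/100.$$
By Lemma 2.2, none of the invariant sets at levels $n,\dots,n'+1$ has a cap.

Let $\Lambda$ be the square grid of mesh $\beta Z/100$, based at $z$, in $z+[0,Y/100]+i[0,Y/100]$. It has at least $(Y/\beta Z)^2$ points, all of height at least $Y$. For $p\in\Lambda$, composing the maps of Lemma 3.2 gives a point $p'$ at level $n'$ with $\operatorname{Im}p'\ge Z$, and a conformal map $\Theta_p$ on $B(p',Z/2)$ with $\Theta_p(p')=p$. Since $\sum_j1/Z_j\le2/y$ is small, the derivative estimates of that lemma give
$$\tfrac12\beta|v-v'|\le|\Theta_p(v)-\Theta_p(v')|\le2\beta|v-v'|.\tag{11}$$

Take the points $w_i$ of Lemma 3.4 for $J=[\operatorname{Im}p',\operatorname{Im}p'+Z/100]$. For each $i$, and each integer $k$ with $|\operatorname{Re}(\chi(w_i)+k-p')|\le Z/100$, create a child at level $n'+1$. Its disk is $B(w_i,Y_i/2)$, and its map is $\Theta_p\circ(\chi+k)$. It is a node, because by (1)
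$$\operatorname{Im}w_i\ge Y_i\ge h_{n'}(Z-C_2)\ge R_{n'+1}(y)+2C_2.$$
Give equal weight to the points of $\Lambda$, and divide the weight of each equally among its children.

By Koebe's growth theorem, $\chi(B(w_i,Y_i/2))\subset B(\chi(w_i),2r)$. So the image of a child of $p$ lies in $B(p,\beta Z/20)\subset B(z,Y/4)$. Properties (a) and (b) follow, with $\rho=\beta r/Y\le1/y$.

We prove (c). Each $p$ has at least $cZ^2/r$ children. A disk of radius $v\ge r$ at level $n'$ contains at most $C(v/r)\max(1,v)$ of the corresponding points $\chi(w_i)+k$. For $v\le Z$ their proportion is therefore at most
$$Cv\max(1,v)/Z^2\le C(v/Z)^\sigma.\tag{12}$$
For $v\ge1$ this inequality holds because $\sigma\le2$. For $v\le1$ it holds because $(v/Z)^{1/t}\ge c_1/Z$. For $v>Z$ the proportion is trivially at most $(v/Z)^\sigma$.

Now take a disk of radius $uY$ at level $n$, with $\rho\le u\le1$. If $uY\ge\beta Z$, it meets at most $C(uY/\beta Z)^2$ of the disks $B(p,\beta Z/20)$, so the weight in question is at most $Cu^2\le Cu^\sigma$. If $uY<\beta Z$, it meets at most $C$ of them. By (11) and (12) the weight is then at most
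$$C(\beta Z/Y)^2\,(uY/\beta Z)^\sigma\le Cu^\sigma.\qquad\diamondsuit$$

**Proof of Main Theorem.**

We begin with (B). A non-degenerate continuum has dimension at least 1, so we may assume $\tau(\alpha)<\infty$. Keep $t$ and $\sigma$ as above, and fix $0<\sigma'<\sigma$.

Let $K$ be a hedgehog of $f$. After a dilation we may assume that $K\not\subset\mathbf D$, that $f$ is univalent on a neighbourhood of $K\cup\overline{\mathbf D}$, and that $f$ lifts by $E$ to a map $F\in S(\alpha)$. Then $\hat K=E^{-1}(K)\cap\mathbf H$ is $F$-invariant in $\mathbf H$. It has no cap $P$, since $E(P)\cup\{0\}$ would be a proper open and closed subset of $K$. So there is a node at level 0 with invariant set $\hat K$.

From any node, choose successive descendants at random according to their weights. For large $y$, (b) and Koebe's theorem make all the maps $g_i$ $\frac12$-Lipschitz on $\frac12\overline{\mathbf D}$. The nested images of $\frac12\overline{\mathbf D}$ along a branch therefore shrink to a point. Each of them meets the invariant set of the starting node, so the limit point belongs to that set. Let $\mu$ be its law. It is a probability measure on $\frac12\overline{\mathbf D}$, and it is the weighted average of the measures $(g_i)_*\mu_i$ coming from the children.

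We claim that there is $C_3\ge1$ such that, for every node and every disk $B$ of radius $u$,
$$\mu(B)\le C_3u^{\sigma'}.\tag{13}$$
We prove this for $u\ge2^{-j}$ by induction on $j$, for all nodes at once. The case $j=0$ is trivial, so let $u<1$.

If $u\ge\rho$, then (b) and (c) give $\mu(B)\le Cu^\sigma$. We take this constant as $C_3$.

If $u<\rho$, the children whose images meet $B$ have total weight at most $C\rho^\sigma$. By Koebe's theorem, each set $g_i^{-1}(B)\cap\frac12\overline{\mathbf D}$ lies in a disk of radius $Cu/\rho\ge2u$. The induction hypothesis gives
$$\mu(B)\le C\rho^{\sigma-\sigma'}C_3u^{\sigma'}.$$
This is at most $C_3u^{\sigma'}$ when $y$ is large, because $\rho\le1/y$. So (13) holds.

By the mass distribution principle, $\hat K$ has Hausdorff dimension at least $\sigma'$, and hence so does $K$. Letting $\sigma'\to\sigma$ and $t\to\tau(\alpha)$ proves (B).

For (A), suppose first that $\tau(\alpha)>1$, and take the map $f$ given by Proposition 2.7. It is non-linearisable, since otherwise it would have small invariant closed disks, of dimension 2. Its hedgehogs in $\overline{\mathbf D}$, which exist by Perez-Marco's theorem, have dimension $1+1/\tau(\alpha)$ by Proposition 2.7 and (B).

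If $\tau(\alpha)=1$, take any non-linearisable germ with rotation number $\alpha$ ([Y1]) and rescale it. By (B), all its hedgehogs have dimension 2. $\diamondsuit$

## 4. Remarks.

1. Since $h_\theta(x)\le(x+1)/\theta$ for $x\ge0$, we have $R_n(y)\le(y+2)Q_n$. Hence
$$\tau(\alpha)\ge\limsup_{n\to\infty}\frac{\log\ell_n}{\log Q_n}.$$
So a hedgehog of dimension 1 exists as soon as, for every $N$, one has $Q_{n+1}\ge\exp(Q_n^N)$ infinitely often.

2. Much slower growth suffices if it is regular: *if $\alpha$ is non-Brjuno and $\ell_n\ge Q_n^\gamma$ for some $\gamma>0$ and all large $n$, then $\tau(\alpha)=\infty$.* This applies, for example, when $\ell_n$ is comparable to $Q_n/n$.

   To see it, put $x_n=R_n(y)$ and $x_n'=R_n(y+1)$, so that $x_n'-x_n\ge2^n$. By Lemma 2.1, $x_n'<\ell_n$ for $n$ in an infinite set $\mathcal N$. Along $\mathcal N$ we have $x'_{n+1}/x_{n+1}=e^{x'_n-x_n}\to\infty$. The function $(h(x)+1)/(x+1)$ increases for $x\ge1$, so the sequence $(x_n'+1)/(x_n+1)$ increases, and therefore tends to infinity. Along $\mathcal N$ we get
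   $$\log x_{n+1}=x_n=o(\ell_n)=o(\log Q_{n+1}),$$
   whereas $\log\ell_{n+1}\ge\gamma\log Q_{n+1}$.

3. Every $t\in[1,\infty)$ is a value of $\tau$. Let all partial quotients of $\alpha$ equal 3, except at a sparse sequence of indices $n_k$, where they are chosen so that $\ell_{n_k}$ is comparable to $Q_{n_k}^t$. Then $\alpha$ is non-Brjuno, and $\tau(\alpha)\ge t$ by Remark 1. At the other indices, $R_{n+1}(y)\ge(1-2^{-n-1})R_n(y)/\alpha_n$. So
$$R_{n_k}(y)\ge c\,Q_{n_k}/Q_{n_{k-1}+1}=Q_{n_k}^{1-o(1)}$$
if the sequence is sparse enough, and $\tau(\alpha)=t$. Thus every number in $[1,2]$ is the minimal dimension for some rotation number.

4. Hausdorff dimension cannot be replaced by upper box dimension, which is 2 for every hedgehog. Given $n$, put $Y=y+\sum_{j<n}(\ell_j+C_1)/Q_j$ with $y$ a large constant. Lemma 3.2 then applies $n$ times in succession. As in (11), every point of $\mathbf H_Y$ lies within $4/Q_n$ of $\hat K$. Since $\log Q_n=\sum_{j<n}\ell_j$, we have $Y=o(\log Q_n)$. So $K$ contains $cQ_n^2$ points at mutual distances at least $Q_n^{-1-o(1)}$.

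5. The examples of [B1] come in an uncountable commuting family. Part (A) gives one map for each rotation number, and we make no claim about its centraliser. By part (B), every irrational rotation number in a family as in [B1] must satisfy $\tau=\infty$.
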